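\documentclass{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem*{thmA}{Topological Theorem}
\newtheorem*{thmB}{Flexibility Theorem}
\newtheorem*{thmC}{Unfolding Theorem}
\newtheorem*{thmD}{Dichotomy Theorem}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newcommand{\C}{\mathbb C}
\newcommand{\D}{\mathbb D}
\newcommand{\N}{\mathbb N}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\e}{\mathbf e}
\newcommand{\G}{\mathcal G}
\newcommand{\Id}{\mathrm{Id}}

\begin{document}

\title[Non-existence of moduli for irrational saddles]{Non-existence of moduli and normal forms for Cremer germs, irrational saddles and their unfoldings}
\author{Claude}
\date{Autonomous unpublished manuscript}
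\keywords{Normal forms, modulus space, holomorphic vector fields, Cremer points, unfoldings, Borel reducibility}

\begin{abstract}
We determine which elementary singularities of planar holomorphic foliations can be classified by moduli or normal forms: this is possible if and only if the eigenratio is not a negative non-Brjuno irrational number. For each excluded eigenratio the topological classification is impossible as well. The same holds for germs of diffeomorphisms of $(\C,0)$ with non-Brjuno rotation number. We also prove that every non-linearizable germ with irrational rotation number has an infinite-dimensional family of deformations which are $C^\infty$ conjugate to it and pairwise analytically distinct. This answers a question of K.~Biswas. Finally, unfoldings of irrational saddles have no modulus, even for Diophantine eigenratios.
\end{abstract}

\maketitle

\section{Introduction}

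To classify germs of dynamical systems is to attach to each of them a \emph{modulus}, which determines its conjugacy class, or a \emph{normal form}, which represents that class. For an elementary singular point of a planar holomorphic vector field, the outcome depends on the ratio $\lambda$ of the eigenvalues. Poincar\'e and Dulac dealt with $\lambda\notin\R_{\le0}$. When $\lambda$ is a negative Brjuno number the foliation is linearizable~\cite{Br}. For resonant saddles and saddle-nodes, J.~\textsc{Martinet} and J.-P.~\textsc{Ramis}~\cite{MR1,MR2} found functional moduli, parallel to those of J.~\textsc{\'Ecalle} and S.~\textsc{Voronin}~\cite{Ec,Vo} for parabolic fixed points. Analytic normal forms came later~\cite{Lo,ST,Te}.

The resonant theory extends to unfoldings~\cite{MRR,RT1,CR}. In particular, C.~\textsc{Rousseau} and L.~\textsc{Teyssier}~\cite{RT2} obtained essentially unique normal forms for unfoldings of saddle-nodes with an analytic center manifold, as a step in the general program of describing conjugacy classes near stationary points.

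\subsection{Scope of the paper}

One case is missing from this list: saddles whose eigenratio is an irrational number violating the Brjuno condition. They occur in every generic unfolding of a saddle-node, and irrational saddles are described in~\cite{Te} as the case that remains out of reach. Through holonomy the problem is that of classifying \emph{Cremer germs}, the non-linearizable germs of $\mathrm{Diff}(\C,0)$ with irrational rotation number.

We show that this case has no solution by moduli or normal forms. The obstruction persists under three natural changes of the question: passing to topological conjugacy, fixing the smooth conjugacy class, and replacing germs by their unfoldings.

\subsection{Earlier work on non-linearizable germs}

For every non-Brjuno rotation number J.-C.~\textsc{Yoccoz}~\cite{Yo} built germs with periodic orbits converging to the fixed point, and showed that there are uncountably many analytic classes. R.~\textsc{P\'erez-Marco}~\cite{PM1} refined this construction so as to control the periodic orbits, and found Cremer germs that have none. He later attached to every Cremer germ invariant continua, called hedgehogs, and analytic circle diffeomorphisms~\cite{PM2}.

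The work closest to ours is that of K.~\textsc{Biswas}~\cite{Bi2}, who raised the question whether a Cremer germ always has non-trivial quasiconformal deformations. He treated germs with repelling cycles accumulating at the origin, by varying their multipliers. His Theorem~1.1 states that two such deformations are analytically conjugate exactly when the sequences of multipliers eventually agree. With Yoccoz's cycles and Theorem~\ref{KL} below, that statement points to the absence of analytic moduli, although this consequence is not drawn there. We do not use it. It does not concern topological conjugacy, since all the deformations are topologically conjugate. Nor can the method give smooth conjugacies, which preserve multipliers, or reach germs without cycles.

Our formulation of impossibility follows the anti-classification results of ergodic theory and smooth dynamics, such as~\cite{FRW}. The introduction of~\cite{Pe} surveys them, including P.~\textsc{Kunde}'s theorem on smooth conjugacy of circle diffeomorphisms.

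\subsection{Summary of the paper's content}

We build three families of germs, each indexed by sequences $t=(t_n)$. In each family two germs are equivalent if and only if the sequences eventually agree. A theorem of A.~\textsc{Kechris} and A.~\textsc{Louveau} says that this relation has no modulus.

In the first family $t_n$ fixes the rotation number of a small cycle. In the second one it changes the complex structure along orbits that pass close to the fixed point and escape in both directions of time. In the third one it is a formal invariant at a resonant value of the parameter.

\section{Statement of the main results}

For real $\alpha$, let $\G_\alpha$ be the set of holomorphic germs $f(z)=e^{2i\pi\alpha}z+O(z^2)$. An irrational $\alpha$ with convergents $p_n/q_n$ is \textbf{non-Brjuno} if $\sum q_n^{-1}\log q_{n+1}=\infty$. Sets of germs carry the Borel structure generated by the Taylor coefficients.

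\subsection{Moduli}

\begin{defn}\label{modulus}
A \textbf{modulus} for an equivalence relation $\sim$ on a standard Borel space $\mathcal S$ consists of a standard Borel space $\mathcal M$, a Borel action of a Polish group $H$ on $\mathcal M$, and a Borel map $\mathfrak m:\mathcal S\to\mathcal M$ such that
\[
f\sim g\iff \mathfrak m(g)\in H\cdot\mathfrak m(f).
\]
\end{defn}

This is a weak requirement. The invariants may be countably many numbers or power series, given up to the action of any Lie group, countable group or group of formal changes of variables. Normal forms that are unique up to such an action, and depend on the germ in a Borel way, are a special case. The rescalings by units of $\C\{\varepsilon\}$ in~\cite{RT2} are also of this kind, because on convergent normal forms they have the same orbits as the Polish group $\C[[\varepsilon]]^\times$.

For sequences $s,t$ we write $s\,E_1\,t$ if $s_n=t_n$ for all large $n$.

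\begin{thm}[{\cite[Theorem 4.2]{KL}}]\label{KL}
If $I$ is an uncountable Polish space, the relation $E_1$ on $I^\N$ has no modulus.
\end{thm}

Hence $\sim$ has no modulus as soon as there is a Borel family $(f_t)_{t\in I^\N}$ with $f_s\sim f_t\iff s\,E_1\,t$.

\subsection{Germs with a given rotation number}

\begin{thmA}
For every non-Brjuno $\alpha$ there is a continuous family $(g_t)_{t\in[0,1]^\N}$ in $\G_\alpha$, univalent on the unit disk, for which the following conditions are equivalent.
\begin{enumerate}
\item $s\,E_1\,t$.
\item The germs $g_s$ and $g_t$ are analytically conjugate.
\item The germ $g_s$ is topologically conjugate to $g_t$ or to $g_t^{-1}$.
\end{enumerate}
In particular, none of the relations of topological, quasiconformal, smooth or analytic conjugacy on $\G_\alpha$ has a modulus.
\end{thmA}

\subsection{Deformations of a given germ}

\begin{thmB}
Let $f\in\G_\alpha$ be any Cremer germ. There is a family $(w_t)_{t\in\overline\D^\N}$ of quasiconformal $C^\infty$ diffeomorphisms of $\C$ fixing $0$, with $w_0=\Id$, such that the germs $f_t:=w_t\circ f\circ w_t^{-1}$ have the following properties.
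\begin{enumerate}
\item They belong to $\G_\alpha$ and are holomorphic on a common disk. They depend continuously on $t$ and holomorphically on each $t_n$.
\item $f_s$ and $f_t$ are analytically conjugate if and only if $s\,E_1\,t$.
\end{enumerate}
\end{thmB}

Thus no modulus separates the analytic classes inside the smooth class of $f$. By repeating each coordinate infinitely often, one gets an infinite-dimensional holomorphic family through $f$ of pairwise non-conjugate germs. This answers the question of~\cite{Bi2}.

\begin{rem}
Call $f\in\mathrm{Diff}(\C,0)$ \emph{smoothly rigid} if every holomorphic germ conjugate to $f$ by an orientation-preserving $C^\infty$ diffeomorphism is analytically conjugate to $f$. Linearizable germs are smoothly rigid, and so are parabolic ones~\cite{MR2,AR}. Therefore smooth rigidity fails exactly for Cremer germs.
\end{rem}

\subsection{Unfoldings}

A \textbf{generic unfolding} at $\alpha\in\R$ is a holomorphic germ at $(\alpha,0)\in\C^2$ of the form $F_\theta(z)=e^{2i\pi\theta}z+O(z^2)$. The parameter $\theta$ is canonical, being determined by the multiplier. Two unfoldings are \textbf{conjugate} if they are related by changes of variable $h_\theta\in\mathrm{Diff}(\C,0)$ holomorphic in $(\theta,z)$ near $(\alpha,0)$.

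\begin{thmC}
For every $\alpha\in\R$ there is a continuous family $(F^t)_{t\in\overline\D^\N}$ of generic unfoldings at $\alpha$, with each $F^t_\alpha$ linearizable, such that $F^s$ and $F^t$ are conjugate if and only if $s\,E_1\,t$.
\end{thmC}

\subsection{Application: elementary singularities}

Let $\mathcal X_\lambda$ be the set of germs of holomorphic vector fields with an isolated singularity at $0\in\C^2$ and eigenvalues $1,\lambda$. Two of them are (analytically or topologically) \textbf{orbitally equivalent} if a local biholomorphism or homeomorphism fixing $0$ sends one foliation to the other. A generic unfolding of a saddle of eigenratio $-\alpha$ is a holomorphic family $X_\theta\in\mathcal X_{-\theta}$, $\theta\in(\C,\alpha)$. Equivalences between unfoldings are required to be holomorphic in $\theta$.

\begin{thmD}
\
\begin{enumerate}
\item Analytic orbital equivalence on $\mathcal X_\lambda$ has a modulus if and only if $\lambda$ is not a negative non-Brjuno number.
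\item If $\lambda$ is a negative non-Brjuno number, topological orbital equivalence on $\mathcal X_\lambda$ has no modulus either.
\item For every negative irrational eigenratio, analytic orbital equivalence of generic unfoldings has no modulus.
\end{enumerate}
\end{thmD}

\begin{proof}
The existence part of (1) is classical. There are at most two classes for $\lambda\notin\R_{\le0}$, and only one in the Brjuno case. For rational $\lambda\le0$ one has the moduli of~\cite{MR1,MR2}. They are Borel because they can be chosen continuous on each of countably many compact sets covering $\mathcal X_\lambda$.

Now let $\alpha=-\lambda>0$ be irrational. Every saddle is orbitally equivalent to a vector field
\[
X_A=x\partial_x-y\,(\alpha+xA(x,y))\,\partial_y
\]
with $A$ holomorphic and bounded by $k$ on $\{|x|<2,\ |y|<1/k\}$ for some integer $k$. Its holonomy along the clockwise circle $\{|x|=1,\ y=0\}$ belongs to $\G_\alpha$. We use two known facts. Every element of $\G_\alpha$ is analytically conjugate to such a holonomy~\cite{PY}. Two such vector fields are analytically orbitally equivalent if and only if their holonomies are analytically conjugate~\cite{MM}. Both facts hold with a holomorphic parameter $\theta$ in place of $\alpha$, see~\cite{ST} and~\cite[\S5.2 and \S5.6]{RT2}.

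Take the family $(g_t)$ of the Topological Theorem. For given $k$, consider the pairs $(t,A)$ such that $A$ satisfies the above bound and the holonomy of $X_A$ is conjugate to $g_t$ by an element of the compact set $\mathcal H_{1/k}$ defined in Section~\ref{prelim}. They form a compact set, which therefore has a Borel section over its projection to $t$-space. These projections cover $[0,1]^\N$. Using the least possible $k$ for each $t$, we obtain a Borel family $X^t\in\mathcal X_\lambda$ with holonomy conjugate to $g_t$. Theorem~\ref{KL} then gives (1). The same argument applied to $(F^t)$ gives (3).

For (2), suppose that $X^s$ and $X^t$ are topologically equivalent. The two separatrices are the only leaves that accumulate at $0$ and are closed in a punctured neighborhood of $0$, by the Remmert--Stein theorem. Hence $g_s$ is topologically conjugate to the holonomy of one of the separatrices of $X^t$, or to its inverse. The holonomy of $\{x=0\}$ has rotation number $\pm1/\alpha$. If it occurred, Na\u{\i}shul's theorem (Section~\ref{prelim}) would give $\alpha\pm1/\alpha\in\Z$. Then $\alpha$ would be quadratic, hence a Brjuno number. So $g_s$ is topologically conjugate to $g_t^{\pm1}$, and $s\,E_1\,t$.
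\end{proof}

\subsection{Structure of the paper}

\begin{itemize}
\item Section~\ref{prelim} collects notations and standard tools.
\item The Topological, Flexibility and Unfolding Theorems are proved in Sections~\ref{top}, \ref{flex} and~\ref{unf}. These sections are independent of each other.
\item Section~\ref{last} discusses the limits of the results.
\end{itemize}

\section{Preliminaries}\label{prelim}

\subsection{Notations}

\begin{itemize}
\item $\N=\{0,1,\dots\}$, $\D_r=\{|z|<r\}$, $\D=\D_1$ and $\e(Z)=\exp(2i\pi Z)$.
\item $\mathcal H_r$ is the set of univalent maps $h:\D_r\to\C$ with $h(0)=0$ and $r\le|h'(0)|\le1/r$. It is compact by Koebe's theorem. Each element of $\mathrm{Diff}(\C,0)$ belongs to $\mathcal H_r$ for all small $r$.
\item A quasiconformal homeomorphism of the sphere is \textbf{normalized} if it fixes $0,1,\infty$.
\end{itemize}

\subsection{Quasiconformal maps and multipliers}

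We refer to~\cite{AB,LV} for the following facts. A Beltrami coefficient $\mu$ with $\|\mu\|_\infty\le1/3$ belongs to a unique normalized $2$-quasiconformal map $w$. These maps form a compact family. The value $w(z)$ depends holomorphically on $\mu$, and $w$ is a $C^\infty$ diffeomorphism of $\C$ if $\mu$ is $C^\infty$.

\begin{lem}\label{TW}
With these notations, put $J=\iint_{\D}|\mu(z)|\,|z|^{-2}\,dx\,dy$. Then $|w(z)|\le C_0|z|$ on $\overline\D$, where $C_0$ depends only on an upper bound for $J$.
\end{lem}

\begin{proof}
By the length-area inequality~\cite[Chapter V, \S6]{LV}, the conformal moduli of the annulus $\{r<|z|<1\}$ and of its image differ by $O(J)$. Hence $\min_{|z|=r}|w|\le e^{O(J)}\,r\max_{|z|=1}|w|$. By compactness, the ratio of the maximum to the minimum of $|w|$ on any circle centered at $0$ is bounded by an absolute constant.
\end{proof}

We also use Na\u{\i}shul's theorem~\cite{Na,PM2}: if a holomorphic germ is topologically conjugate to one with multiplier $\e(\omega)$, $\omega\in\R$, then its multiplier is $\e(\pm\omega)$.

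\section{Towers of cycles: proof of the Topological Theorem}\label{top}

We use Yoccoz's inverse renormalization~\cite{Yo}, with a free parameter at the additional fixed point as in~\cite{PM1}. We set it up as a contraction, so that an infinite tower is determined by its parameters and its deep levels only depend on their tail.

Let $\eta=1/100$. Let $\mathcal B$ be the Banach space of bounded holomorphic functions on $\D$ vanishing at $0$, and $\mathcal B_0$ its closed ball of radius $\eta/2$. For $\theta\in\R$ and $\varphi\in\mathcal B$ put
\[
g_{\theta,\varphi}(u)=u\,\e(\theta+\varphi(u)).
\]
A \textbf{cycle} is a periodic orbit contained in $\D\setminus\{0\}$. Its \textbf{height} is the minimum of $-\log|u|$ over its points. It has \textbf{type} $\omega$ if its multiplier is $\e(\pm\omega)$.

\begin{prop}\label{step}
There is an absolute constant $C>0$ with the following property. Let $\theta$ be real with $0<|\theta|<1/2$, and put $a=|\theta|$, $L=1/a$. There is a continuous map $\mathcal U_\theta:[0,\eta)\times\mathcal B_0\to\mathcal B_0$, which is $\frac12$-Lipschitz in its second variable, such that $g=g_{L,\varphi}$ and $\tilde g=g_{\theta,\mathcal U_\theta(b,\varphi)}$ are related as follows.
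\begin{enumerate}
\item $\tilde g$ is univalent on $\D$. The analytic class of its germ depends only on $\theta$ and on the analytic class of the germ $g$, and not on $b$.
\item If $\log L>C$, then $\tilde g$ has a cycle of type $1/(L+b)$ and height at least $\log L-C$.
\item If $g$ has a cycle of height at least $h\ge CL$, then $\tilde g$ has a cycle of the same type and height at least $ah+\log L-C$.
\item Every cycle of $\tilde g$ has type $0$, or type $1/(L+b)$, or the type of a cycle of $g$ of strictly smaller period.
\end{enumerate}
\end{prop}

We first deduce the theorem, and prove the proposition afterwards.

\subsection{The tower}

Define $\alpha_n\in(-\frac12,\frac12)$ by $\alpha_0\equiv\alpha$ and $\alpha_{n+1}\equiv L_n:=1/|\alpha_n|$ modulo $1$. Put $\beta_{-1}=\beta_0=1$ and $\beta_n=|\alpha_0\cdots\alpha_{n-1}|\le2^{-n}$. Since $\alpha$ is non-Brjuno, $\sum\beta_n\log L_n=\infty$, see~\cite{Yo}.

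For $t\in[0,1]^\N$ define $b_n\in[0,\eta)$ by
\[
L_n+b_n=\frac\eta2\Big(\lceil 2L_n/\eta\rceil+2^{-n-2}(2+t_n)\Big),
\]
and let $\omega_n(t_n)=1/(L_n+b_n)\in(0,\frac12)$. The intervals $2^{-n-2}[2,3]\subset(0,1)$ are disjoint. So the number $\omega_n(t_n)$, even up to sign and modulo $1$, determines both $n$ and $t_n$.

By contraction there is a unique sequence $(\varphi_n)$ in $\mathcal B_0$ with
\[
\varphi_n=\mathcal U_{\alpha_n}(b_n,\varphi_{n+1})\qquad(n\in\N),
\]
and $\varphi_n$ is a continuous function of $(t_m)_{m\ge n}$. Put $g^{(n)}=g_{\alpha_n,\varphi_n}$ and $g_t=g^{(0)}$. Proposition~\ref{step} applies to each pair $(g,\tilde g)=(g^{(n+1)},g^{(n)})$.

If $s_n=t_n$ for $n\ge N$, the two towers share the map $g^{(N)}$. Applying item (1) $N$ times shows that $g_s$ and $g_t$ are analytically conjugate. By item (4) and induction on the period,
\begin{equation}\label{types}
\text{every cycle of $g_t$ has type $0$ or type $\omega_n(t_n)$ for some $n$.}
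\end{equation}

We now find levels whose cycles come close to the origin. The sums
\[
S_n=\sum_{0\le j<n}\big(\beta_j(\log L_j-C)-C\beta_{j-1}\big)
\]
tend to $+\infty$. Hence the set $\mathcal N$ of those $N\ge1$ such that $S_{N+1}>S_n$ for all $n\le N$ is infinite. It does not depend on $t$. For $N\in\mathcal N$ define $h_0,\dots,h_N$ by $\beta_nh_n=\sum_{j=n}^N\beta_j(\log L_j-C)$. Then
\[
h_N=\log L_N-C,\qquad h_n=|\alpha_n|h_{n+1}+\log L_n-C,\qquad h_0>S_{N+1}.
\]
For $1\le n\le N$, the inequality $S_{N+1}>S_n$ gives $\beta_nh_n>C\beta_{n-1}$, that is $h_n>CL_{n-1}$. We may therefore apply item (2) at level $N$, then item (3) at levels $N-1,\dots,0$. Thus $g_t$ has a cycle of type $\omega_N(t_N)$ and height at least $S_{N+1}$. These cycles converge to $0$ as $N\to\infty$ in $\mathcal N$.

Suppose that $g_s$ is topologically conjugate to $g_t^{\pm1}$. For large $N\in\mathcal N$, the cycle of $g_s$ of type $\omega_N(s_N)$ lies in the domain of the conjugacy. By Na\u{\i}shul's theorem its image is a cycle of $g_t$ of the same type, and~\eqref{types} forces $s_N=t_N$. The theorem follows by setting $t_n=0$ for $n\notin\mathcal N$ and renumbering the other coordinates. \qed

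\subsection{Construction of $\mathcal U_\theta$}

For the moment we allow $\|\varphi\|<\eta$ and complex $b$ with $|b|<\eta$. Let $T(Z)=Z+1$ and
\[
G(Z)=\begin{cases}Z+L+\varphi(\e(Z))&\text{if }\Im Z>0,\\ Z+L+b&\text{if }\Im Z<0.\end{cases}
\]
The map $G$ commutes with $T$, and lifts $g$ in the upper half-plane. By the Schwarz lemma, $\varphi\circ\e$ and its derivative are bounded by $7\eta e^{-2\pi\Im Z}$ for $\Im Z\ge1$, so $G$ is injective there.

\subsubsection{Gluing}
Put $\kappa(y)=G(iy)-iy-L$ for $|y|\ge1$, and extend $\kappa$ affinely to $[-1,1]$. Then $|\kappa|,|\kappa'|\le\eta$. The map
\[
\chi(x+iy)=x+iy+\max(0,x-L+1)\,\kappa(y)
\]
sends $\{0\le x\le L\}$ onto the closed strip $\Sigma$ bounded by $i\R$ and the curve $y\mapsto iy+L+\kappa(y)$. It is $2$-quasiconformal, since $\chi-\Id$ is $2\eta$-Lipschitz. Its Beltrami coefficient is supported in $\{L-1\le x\le L\}$, and is $O(e^{-2\pi y})$ for $y\ge1$. The function
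\[
P(Z)=\frac a{\e(-aZ)-1}
\]
identifies $\C/L\Z$ with the sphere minus $\{0,-a\}$, the upper end corresponding to $0$. Let $w$ be the normalized quasiconformal map for which
\[
\Pi=w\circ P\circ\chi^{-1}
\]
is conformal inside $\Sigma$. Let $\mu$ be the Beltrami coefficient of $w$, and $p=w(-a)$.

The map $\Pi$ glues the two sides of $\Sigma$, and $\Pi(G(iy))=\Pi(iy)$ for $|y|\ge1$. By Morera's theorem, the relation $\Pi\circ G=\Pi$ extends $\Pi$ to a local biholomorphism on $\{|\Im Z|>3,\ -\frac32<\Re Z<L+\frac32\}$. It also extends $\Pi$ to the part of any vertical strip where $\Im Z$ is large enough.

Let $Q$ be the set of $Z\in\Sigma$ with $|\Im Z|\le4$ and $\operatorname{dist}(\Re Z,\{0,L\})\le2$. On $\chi^{-1}(Q)$ we have $|\e(-aZ)-1|=O(a)$, hence $|P|\ge c_0$ for an absolute constant $c_0>0$. By compactness, $\Pi(Q)$ misses a disk $\D_c$ of absolute radius.

\subsubsection{The new germ}
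Since $T$ commutes with $G$, the formula
\[
F^\pm(\Pi(Z))=\Pi(Z\pm1),\qquad Z\in\Sigma\setminus Q,
\]
defines injective holomorphic maps off $\Pi(Q)\cup\{0,p\}$. They extend by fixing $0$ and $p$, so they are univalent on $\D_c$. They are inverse to each other.

On the strip $0<\Re Z<L-2$ we have
\begin{equation}\label{open}
F^+(w(P(Z)))=w(P(Z+1)).
\end{equation}
As $\mu(z)\to0$ when $z\to0$, the normalized maps $\zeta\mapsto w(z\zeta)/w(z)$ tend to the identity when $z\to0$. Moreover $P(Z+1)/P(Z)\to\e(a)$ when $\Im Z\to+\infty$. Hence~\eqref{open} gives $(F^\pm)'(0)=\e(\pm a)$.

Let $F=F^\pm$, the sign being that of $\theta$. Define $\tilde\varphi=\mathcal U_\theta(b,\varphi)\in\mathcal B$ by
\[
F(\rho u)=\rho u\,\e(\theta+\tilde\varphi(u)).
\]
By Koebe's theorem there is an absolute $\rho<c/2$ for which $\|\tilde\varphi\|\le\eta/8$.

The function $w\circ P$ is holomorphic in $(b,\varphi,Z)$ for $0<\Re Z<L-1$. By~\eqref{open}, locally in $(b,\varphi)$, the map $F$ depends holomorphically on $(b,\varphi)$ on an open subset of $\D_{c/2}$. Being uniformly bounded on $\D_{c/2}$, it does so on this whole disk. Thus $\mathcal U_\theta$ is holomorphic, and Cauchy's estimate shows that it is $\frac12$-Lipschitz in $\varphi\in\mathcal B_0$.

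\subsubsection{A uniform estimate}
We claim that, for an absolute constant $C_0$,
\begin{equation}\label{lin}
|w(z)|\le C_0|z|\qquad(|z|\le1).
\end{equation}
We bound the integral $J$ of Lemma~\ref{TW} in the coordinate $Z=x+iy$. There $|z|^{-2}$ becomes $|P'/P|^2$, with $P'/P=2i\pi a/(1-\e(aZ))$, and we integrate over a strip of width $1$.
\begin{itemize}
\item For $y\ge1$, the function $P'/P$ is uniformly bounded and $|\mu|=O(e^{-2\pi y})$.
\item For $y\le-1$, we have $|P'/P|\le1/|y|$.
\item The part $|y|\le1$ is sent into $\{|z|\ge c_0\}$.
\end{itemize}
Each part contributes a bounded amount to $J$, which proves~\eqref{lin}.

\subsection{Proof of Proposition~\ref{step}}

We take $C=\max(13,\log(5C_0/\rho))$.

(1) Let $(b_1,\varphi_1)$ be other data, with corresponding objects $g_1,G_1,\Pi_1,F_1$. An analytic conjugacy from $g$ to $g_1$ lifts to a map $H(Z)=Z+\mathrm{const}+o(1)$, defined for large $\Im Z$ and commuting with $T$. The maps $H\circ G$ and $G_1\circ H$ differ by an integer, which is seen to vanish by letting $\Im Z\to+\infty$. So $\Pi(Z)\mapsto\Pi_1(H(Z))$ is a well-defined holomorphic map near $0$. Its inverse is obtained from $H^{-1}$, and it conjugates $F$ to $F_1$.

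(2) The function $\e(-Z/(L+b))$ induces a local coordinate at $p$, in which $F$ is the multiplication by $\e(\mp1/(L+b))$. By~\eqref{lin}, $|p/\rho|\le C_0a/\rho$.

(3) Consider a cycle of $g$ of period $q$ whose preimage $\mathcal O$ under $\e$ lies in $\{\Im Z>4\}$. This holds if the height is at least $CL$. The set $\mathcal O$ is one orbit of the action of $\Z^2$ generated by $T$ and $G$. The stabilizer of a point is generated by $T^{-m}G^q$ for some $m$, and $m>q$ because $\Re(G(Z)-Z)>1$. Therefore $T$ permutes cyclically the $m$ orbits of $G$ in $\mathcal O$, and $\Pi(\mathcal O\cap\Sigma)$ is a periodic orbit of $F^+$ of period $m$. In the coordinate $Z$ the return maps of $g$ and $F^+$ are $T^{-m}G^q$ and $G^{-q}T^m$. Their multipliers are inverse to each other.

If the height is at least $h\ge CL$, then $\Im\chi^{-1}(Z)\ge h/2\pi-\eta$ on $\mathcal O\cap\Sigma$. Hence
\[
|P(\chi^{-1}(Z))|\le\frac a{e^{ah-1}-1}\le5ae^{-ah}.
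\]
By~\eqref{lin} we get $-\log|\Pi(Z)/\rho|\ge ah+\log L-C$, which is positive.

(4) Take a periodic orbit of $F^+$ in $\D_\rho\setminus\{0,p\}$, of period $m$, and lift it to $\Sigma$. The lifted point moves by $T$, and is brought back by $G^{-1}$ each time it leaves $\Sigma$. This happens $q\ge1$ times, and only where $|\Im Z|>4$. Each return changes $\Im Z$ by at most $\eta$. So the whole lift lies in $\{\Im Z>4\}$ or in $\{\Im Z<-4\}$, and the return map is $G^{-q}T^m$. In the lower half-plane this is a translation with a fixed point, hence the identity. In the upper half-plane the orbit comes from a cycle of $g$ as in (3), which has the same type and a smaller period. \qed

\section{Smooth deformations: proof of the Flexibility Theorem}\label{flex}

Fix a Cremer germ $f$, and $R>0$ such that $f$ and $f^{-1}$ are univalent near $\overline\D_{2R}$. Put $U=\overline\D_R$. We first find orbits along which the complex structure can be changed freely. The main task is then to prove that these changes affect the analytic class. There may be no cycle on which to read an invariant, and the centralizer of $f$ may be uncountable. We use a dimension count instead.

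\subsection{Transient orbits}

A point of $U$ is \textbf{transient} if its forward orbit and its backward orbit both leave $U$. The next lemma, which is false for parabolic germs, rests on P\'erez-Marco's use of harmonic measure on hedgehogs.

\begin{lem}\label{transient}
Transient points accumulate at $0$.
\end{lem}

\begin{proof}
By~\cite[Theorems 1 and 2]{PM2} there is a full continuum $K\subset\overline\D_{2R}$ which contains $0$, meets $\partial\D_{2R}$ and satisfies $f(K)=K$. Moreover, if $\phi$ maps the exterior of $\overline\D$ conformally onto the exterior of $K$, fixing $\infty$, then $\phi^{-1}\circ f\circ\phi$ extends to an analytic circle diffeomorphism $\gamma$ with rotation number $\alpha$.

We have $0\in\partial K$, since otherwise the iterates of $f$ would be bounded near $0$ and $f$ would be linearizable. The non-tangential limit $\phi^*$ exists almost everywhere on the circle, and satisfies $\phi^*\circ\gamma=f\circ\phi^*$. It sends Lebesgue measure to the harmonic measure of $K$, whose support is $\partial K$. So the sets $\{|\phi^*|>R\}$ and $\{|\phi^*|<\epsilon\}$ have positive measure, for every $\epsilon>0$.

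A $C^2$ circle diffeomorphism with irrational rotation number is ergodic for Lebesgue measure~\cite[Chapter VII]{He}. It is also conservative: a wandering set of positive measure could be split in two, giving two disjoint invariant sets of positive measure. Hence almost every point visits $\{|\phi^*|>R\}$ in both directions of time. Take such a point in $\{|\phi^*|<\epsilon\}$. Its image under $\phi^*$ is transient.
\end{proof}

Let $z$ be transient, and let $-j<0<k$ be its first exit times from $U$. Let $W$ be a closed round disk centered at $z$, so small that $f^{-j}(W)$ and $f^k(W)$ miss $U$, and that the \textbf{pieces} $f^l(W)$, $-j<l<k$, are pairwise disjoint and miss $0$. For a set $E\subset W$ and a Beltrami coefficient $\nu$ supported in $W$, put
\[
\widehat E=\bigcup_{-j<l<k}f^l(E),\qquad \widehat\nu=\sum_{-j<l<k}(f^l)_*\nu .
\]
If $z'$ and $f(z')$ lie in $U$, then $z'\in\widehat W$ if and only if $f(z')\in\widehat W$. Thus $\widehat\nu$ is $f$-invariant on $U\cap f^{-1}(U)$. Also, an orbit starting in $U\setminus\widehat W$ avoids $\widehat W$ as long as it stays in $U$.

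By Lemma~\ref{transient} we can therefore choose such disks $W_0,W_1,\dots$ inductively so that, with $d_n=\max_{W_n}|z|$:
\begin{itemize}
\item $d_n$ decreases to $0$ and the sets $\widehat W_n$ are pairwise disjoint;
\item $\widehat W_m$ misses $\overline\D_{2d_n}$ for $m<n$;
\item each piece of $\widehat W_n$ has diameter less than $d_n$.
\end{itemize}
It follows that
\begin{equation}\label{pieces}
\text{every piece meeting $\overline\D_{d_n}$ is contained in $\D_{2d_n}$.}
\end{equation}
Finally, choose $r_n\to0$ such that all normalized $2$-quasiconformal maps send $\D_{2d_n}$ into $\D_{r_n/2}$.

\subsection{Reduction of the proof}

Enumerate the pairs $(n,k)$ with $n\ge0$, $k\ge1$ as $(n_i,k_i)_{i\ge1}$. Choose pairwise disjoint closed round disks $\Delta_i\subset W_{n_i}$. We shall construct smooth Beltrami coefficients $\nu_i(\tau)$, supported in $\Delta_i$ and holomorphic in $\tau\in\D_2$, such that
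\begin{equation}\label{small}
\nu_i(0)=0,\qquad\|\widehat\nu_i(\tau)\|_{C^i}\le\epsilon_i\le2^{-i}/3 .
\end{equation}
Then $\mu_t=\sum_i\widehat\nu_i(t_{n_i})$ is smooth, $f$-invariant near $0$, and continuous in $t$ for the uniform norm. Let $w_t$ be its normalized solution, and $f_t=w_t\circ f\circ w_t^{-1}$.

The maps $f_t$ are holomorphic on a common disk and continuous in $t$. They have the same multiplier as $f$, because $\mu_t(0)=0$. They are holomorphic in $t_n$: this is clear for the partial sums of $\mu_t$, which vanish near $0$, and it passes to the limit. If $s\,E_1\,t$, then $\mu_s-\mu_t$ is supported in finitely many sets $\widehat W_n$. So $w_s\circ w_t^{-1}$ is holomorphic near $0$, and it conjugates $f_t$ to $f_s$.

For the converse we consider the following property of a family $(\mu_t)$, in which $(n,k)=(n_i,k_i)$.
\begin{quote}
$(\mathrm P_i)$ There is no triple $(s,t,h)$ with $|s_n-t_n|\ge1/k$, $|t_n|\ge|s_n|$, $h\in\mathcal H_{r_n}$ and $h\circ f_t=f_s\circ h$ near $0$.
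\end{quote}
Since $\overline\D^\N$ and $\mathcal H_{r_n}$ are compact, $(\mathrm P_i)$ persists under uniformly small $f$-invariant perturbations of $(\mu_t)$.

\begin{prop}\label{key}
Given $\nu_1,\dots,\nu_{i-1}$ and $\epsilon_i>0$, there is $\nu_i$ as in~\eqref{small} such that the finite sum $\sum_{j\le i}\widehat\nu_j(t_{n_j})$ satisfies $(\mathrm P_i)$.
\end{prop}

Granting this, we choose the $\epsilon_i$ inductively, so small that the full sum satisfies every $(\mathrm P_i)$. If $h$ is an analytic conjugacy between $f_t$ and $f_s$, then $h$ and $h^{-1}$ belong to $\mathcal H_{r_n}$ for all large $n$. For these $n$ we get $|s_n-t_n|<1/k$ for every $k$. Hence $s\,E_1\,t$, and the theorem is proved.

\subsection{Two estimates}

The first estimate says that the centralizer of $f$ has small dimension, however large its cardinality.

\begin{lem}\label{cent}
Fix $\rho>0$. Let $\mathcal Z$ be the set of holomorphic maps $\sigma:\D_{2\rho}\to\D$ whose germ belongs to $\mathrm{Diff}(\C,0)$ and commutes with $f$. For small $\delta$, the set $\mathcal Z$ is a union of at most $\delta^{-2}$ sets of diameter at most $\delta$ for the uniform norm on $\D_\rho$.
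\end{lem}

\begin{proof}
The multiplier $c=\sigma'(0)$ has modulus $1$, for otherwise the Koenigs coordinate of $\sigma$ would linearize $f$. In a formal coordinate linearizing $f$, the series $\sigma$ commutes with an irrational rotation, so it is linear. Therefore
\[
\sigma(z)=\sum_{j\ge1}Q_j(c)\,(z/2\rho)^j,
\]
where $Q_j$ is a polynomial of degree at most $j$ that does not depend on $\sigma$. Cauchy's estimate gives $|Q_j(c)|\le1$.

Let $N=\lceil\log_2(1/\delta)\rceil+2$. For $j\le N$, the functions $\Re Q_j$ and $\Im Q_j$ are trigonometric polynomials of degree at most $N$ on the unit circle. Cut the circle wherever a non-constant one takes a value in $\frac\delta4\Z\cap[-2,2]$. This yields $O(N^2/\delta)$ points and arcs. If two elements of $\mathcal Z$ have multipliers $c,\tilde c$ in the same arc, then $|Q_j(c)-Q_j(\tilde c)|\le\delta/2$ for $j\le N$. On $\D_\rho$ they differ by at most $\delta/2+2^{1-N}\le\delta$.
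\end{proof}

The second estimate provides deformations of arbitrarily large dimension. Let $\varrho$ be a smooth function on $\C$, equal to $0$ near $0$ and to $1$ for $|\zeta|\ge\frac12$. For small $v\in\C^m$ the map
\[
\chi_v(\zeta)=\zeta+\varrho(\zeta)\sum_{l=1}^mv_l\zeta^{-l}
\]
is a diffeomorphism of $\C$. Its Beltrami coefficient $\nu[v]$ is smooth, supported in $\overline\D_{1/2}$ and holomorphic in $v$, and $\nu[0]=0$. Let $\Gamma=\{|\zeta|=1\}$.

\begin{lem}\label{recover}
Fix $m$ and a compact family $\mathcal K$ of univalent functions on $\D_2$. There is a constant $C$ such that, for all small $v,\tilde v\in\C^m$ and all $\Phi,\tilde\Phi\in\mathcal K$,
\[
|v-\tilde v|\le C\max_\Gamma|\Phi\circ\chi_v-\tilde\Phi\circ\chi_{\tilde v}| .
\]
\end{lem}

\begin{proof}
For $1\le l\le m$ consider the uniformly bounded linear functionals
\[
I_l(\psi)=\frac1{2i\pi}\oint_\Gamma\psi\,\frac{\chi_v^{\,l-1}\,d\chi_v}{\tilde\Phi'\circ\chi_v}.
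\]
By Cauchy's theorem they vanish on $\Phi\circ\chi_v$ and on $\tilde\Phi\circ\chi_v$. Taylor's formula for $\tilde\Phi$ then gives
\begin{align*}
I_l(\tilde\Phi\circ\chi_{\tilde v}-\Phi\circ\chi_v)
&=\frac1{2i\pi}\oint_\Gamma(\chi_{\tilde v}-\chi_v)\,\chi_v^{\,l-1}\,d\chi_v+O(|v-\tilde v|^2)\\
&=\tilde v_l-v_l+O\big((|v|+|\tilde v|)\,|v-\tilde v|\big).
\end{align*}
The error term can be absorbed when $v$ and $\tilde v$ are small.
\end{proof}

\subsection{Proof of Proposition~\ref{key}}

Write $(n,k)=(n_i,k_i)$. Use an affine coordinate $\zeta$ in which $\Delta_i=\{|\zeta|\le3\}$, and let $\Delta'=\{|\zeta|\le\frac12\}$. We take
\[
\nu_i(\tau)=\nu[v(\tau)],\qquad v(\tau)=\tau A+\tau^2B,
\]
where $(A,B)$ lies in a small ball about $0$ in $\C^m\times\C^m$. Call $(A,B)$ \textbf{bad} if $(\mathrm P_i)$ fails for the finite sum. It suffices to show that the bad set has Lebesgue measure zero when $m$ is large.

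The finite sum involves finitely many coordinates of $t$, say $M$, and we ignore the others. Let $w_{t,v}$ be the normalized solution for $\sum_{j<i}\widehat\nu_j(t_{n_j})+\widehat{\nu[v]}$. It is holomorphic in $(t,v)$, hence Lipschitz in $(t,v)$, uniformly on compact sets. It is conformal outside
\[
S=\widehat{\Delta'}\cup\bigcup_{j<i}\widehat\Delta_j ,
\]
a finite union of disjoint closed Jordan disks that misses $0$ and $\Gamma$.

\subsubsection{Constants independent of $m$}
For each bad $(A,B)$ choose a triple $(s,t,h)$ violating $(\mathrm P_i)$, and put
\begin{equation}\label{usigma}
u=h\circ w_{t,v(t_n)},\qquad\sigma=w_{s,v(s_n)}^{-1}\circ u .
\end{equation}
The germ $\sigma$ commutes with $f$. Fix $\rho'<1$ such that $\D_{2\rho'}$ misses $S$. The set $\mathcal H_{r_n}$ and the family of normalized $2$-quasiconformal maps are compact. So there is $\rho<\min(\rho',d_n)$, independent of $m$, such that $\sigma$ maps $\D_{2\rho}$ holomorphically into $\D_{\rho'}$. In particular $\sigma\in\mathcal Z$.

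By the choice of $r_n$, the functions $u$ are defined and uniformly bounded on $\D_{2d_n}$. They are holomorphic off $S$. Let $\Omega$ be the component of $\D_{2d_n}\setminus S$ that contains $0$. It contains $\Gamma$: join $0$ to $\Gamma$ by a segment and go around each disk of $S$ met on the way, which is possible by~\eqref{pieces}. The two-constants theorem gives $\vartheta\in(0,1)$, depending only on $\Omega$, $\Gamma$ and $\rho$, such that for any two of these functions
\begin{equation}\label{two}
\sup_{\D_\rho}|u-\tilde u|=O(\delta)\ \Longrightarrow\ \max_\Gamma|u-\tilde u|=O(\delta^\vartheta).
\end{equation}
We now fix $m>(2M+1)/\vartheta$. From here on, constants may depend on $m$.

On $\Delta_i$ the map $u$ has Beltrami coefficient $\nu[v(t_n)]$. Thus $u=\Phi\circ\chi_{v(t_n)}$, where $\Phi$ stays in a compact family of univalent functions on $\{|\zeta|<2\}$. We shrink the ball of parameters $(A,B)$ so that Lemma~\ref{recover} applies.

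\subsubsection{Counting}
Let $\delta>0$ be small, and put $A^\sharp=A+s_nB$. Then
\begin{equation}\label{vv}
v(s_n)=s_nA^\sharp,\qquad v(t_n)=t_nA^\sharp+t_n(t_n-s_n)B,
\end{equation}
and $|t_n(t_n-s_n)|\ge1/(2k^2)$. Divide the bad set into classes, in each of which $s$, $t$, $A^\sharp$ and $\sigma|_{\D_\rho}$ vary by at most $\delta$. By Lemma~\ref{cent} this can be done with $O(\delta^{-4M-2m-2})$ classes.

Within one class $v(s_n)$ varies by $O(\delta)$. The maps $w_{s,v}$ are uniformly Lipschitz on $\D_{\rho'}$, so $u=w_{s,v(s_n)}\circ\sigma$ varies by $O(\delta)$ on $\D_\rho$. By~\eqref{two} and Lemma~\ref{recover}, $v(t_n)$ varies by $O(\delta^\vartheta)$. By~\eqref{vv}, so does $B$.

Let $s^*$ be the value of $s_n$ at one point of the class. In the coordinates $(A+s^*B,B)$, which preserve volume, the class lies in a product of two balls of radii $O(\delta)$ and $O(\delta^\vartheta)$. The outer measure of the bad set is therefore
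\[
O\big(\delta^{-4M-2m-2}\cdot\delta^{2m}\cdot\delta^{2m\vartheta}\big)=O\big(\delta^{2m\vartheta-4M-2}\big).
\]
The exponent is positive. Letting $\delta\to0$ ends the proof. \qed

\section{Gluing resonances: proof of the Unfolding Theorem}\label{unf}

We insert standard parabolic unfoldings into the linear family, at a sequence of rational parameters. The gluing is a nonlinear Cousin problem, which we solve by iteration as in~\cite[\S5.4]{RT2}.

\subsection{Local models}

Choose distinct rationals $\theta_n=p_n/q_n\to\alpha$, different from $\alpha$. Choose disks $V_n=\{|\theta-\theta_n|<2\rho_n\}$ with disjoint closures contained in $\{0<|\theta-\alpha|<1/20\}$. Let $V$ be the complement in $\C$ of $\alpha$ and of all the disks $\{|\theta-\theta_n|\le\rho_n\}$. Each $V\cap V_n$ is an annulus.

Fix $n$, and write $q=q_n$ and $\varepsilon=2i\pi(\theta-\theta_n)$. For a small constant $c_n>0$ put
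\[
\xi_n=\frac{z(\varepsilon+c_nz^q)}{1+t_nc_nz^q}\,\partial_z,\qquad
B_n=\e(\theta_n)\exp\xi_n,\qquad
\ell_n=z\Big(1+\frac{c_nz^q}\varepsilon\Big)^{(t_n\varepsilon-1)/q},
\]
where $\exp\xi_n$ is the time-one map. Differentiating $\log\ell_n$ gives $\xi_n\cdot\ell_n=\varepsilon\ell_n$. Both $\exp\xi_n$ and $\ell_n$ commute with the rotation $\e(\theta_n)$, hence
\begin{equation}\label{ell}
\ell_n\circ B_n=\e(\theta)\,\ell_n\qquad(\theta\in V\cap V_n).
\end{equation}
As $c_n\to0$ we have $B_n\to\e(\theta)z$ on $V_n\times\D_4$ and $\ell_n\to z$ on $(V\cap V_n)\times\D_4$, uniformly in $t_n\in\overline\D$.

Every bounded holomorphic function $\phi$ on $V\cap V_n$ has a Laurent decomposition $\phi=[\phi]_n^++[\phi]_n^-$. The first term is holomorphic on $V_n$. The second one is holomorphic for $|\theta-\theta_n|>\rho_n$ and vanishes at infinity. Both are bounded by $K\sup|\phi|$, with an absolute constant $K\ge1$.

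Write $\ell_n^{-1}=z+\phi_n(\theta,z)$. We take $c_n$ so small that $|\phi_n|\le2^{-n}/(20K)$ on $(V\cap V_n)\times\D_3$, and that $|B_n-\e(\theta)z|\le1/10$ on $V_n\times\D$.

\subsection{The Cousin problem}

Consider the closed unit ball of the space of bounded holomorphic functions $\psi(\theta,z)=O(z^2)$ on $V\times\D$. The operator
\[
\psi\longmapsto-\sum_n\big[\phi_n(\theta,z+\psi)\big]_n^-
\]
is $\frac1{10}$-Lipschitz on this ball, and its values have norm at most $\frac1{10}$. Its fixed point $\psi$ depends continuously on $t$. Put $\Psi=z+\psi$. Over $V\cap V_n$ we have
\[
\Psi_n:=\ell_n^{-1}\circ\Psi=z+\big[\phi_n(\theta,\Psi)\big]_n^+-\sum_{m\ne n}\big[\phi_m(\theta,\Psi)\big]_m^- .
\]
The right-hand side extends $\Psi_n$ to $V_n\times\D$. For fixed $\theta$, the maps $\Psi$ and $\Psi_n$ are within $\frac1{10}$ of the identity on $\D$. So they are injective on $\D_{1/2}$, and the image of that disk contains $\D_{2/5}$.

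For $|z|<1/10$ and $0<|\theta-\alpha|<1/20$ define
\[
F^t_\theta=\begin{cases}\Psi^{-1}\circ(\e(\theta)\Psi)&\text{if }\theta\in V,\\ \Psi_n^{-1}\circ B_n\circ\Psi_n&\text{if }\theta\in V_n.\end{cases}
\]
The two expressions agree on overlaps by~\eqref{ell}. The function $F^t$ is holomorphic and bounded, so it extends to $\theta=\alpha$. It is a generic unfolding, and it depends continuously on $t$. Any limit of the maps $\Psi(\theta,\cdot)$, as $\theta\to\alpha$ in $V$, linearizes $F^t_\alpha$.

\subsection{Conjugacies}

Suppose that $s_n=t_n$ for $n\ge N$, so that the corresponding maps $\ell_n$ and $B_n$ coincide. The map $(\Psi^s)^{-1}\circ\Psi^t$ over $V$ then agrees on overlaps with the maps $(\Psi_n^s)^{-1}\circ\Psi_n^t$ over $V_n$, $n\ge N$. Together they define a bounded holomorphic conjugacy from $F^t_\theta$ to $F^s_\theta$, tangent to the identity, for $\theta$ in a punctured neighborhood of $\alpha$. It extends to $\theta=\alpha$.

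Conversely, suppose that $F^s$ and $F^t$ are conjugate. For large $n$ the germs $F^s_{\theta_n}$ and $F^t_{\theta_n}$ are then conjugate. The $q$-th iterate of $F^t_{\theta_n}$ is conjugate to the time-$q$ map of
\[
\frac{c_nz^{q+1}}{1+t_nc_nz^q}\,\partial_z .
\]
A germ tangent to the identity has a unique formal infinitesimal generator of order at least $2$. The residue $t_n$ of the $1$-form dual to this vector field is therefore a conjugacy invariant. Hence $s_n=t_n$ for large $n$. \qed

\section{A few words about what is not excluded}\label{last}

Our results concern spaces of analytic germs. They say nothing about finite-dimensional families, such as polynomial maps or polynomial vector fields of a given degree.

They also leave room for invariants that are themselves defined only up to restriction, like the tail of a sequence or the conformal classes of small hedgehogs considered in~\cite{Bi1}. What they show is that such data, if complete, cannot be turned into a modulus or a normal form in the sense of Definition~\ref{modulus}. We do not know whether tails of sequences suffice, that is, whether analytic conjugacy of Cremer germs is Borel reducible to $E_1$.

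\end{document}
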